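\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=25mm]{geometry}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{claim}[teo]{Claim}
\newtheorem{rmk}[teo]{Remark}

\begin{document}

\title{\bf\Large Faber--Krahn inequalities and fractal optimal shapes for fully nonlinear elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent{\bf Abstract.} We minimize, among sets of given volume in dimension $n\geq2$, the principal eigenvalue of a positively homogeneous uniformly elliptic operator $F(D^2u)$. We prove that optimal sets exist and that, for every convex $F$ which does not reduce to a linear operator, their boundaries have Hausdorff dimension strictly larger than $n-1$. In particular, the Faber--Krahn inequality is false for Pucci's maximal operator whenever $\Lambda>\lambda$. It fails even among smooth convex domains close to a ball. For Pucci's minimal operator we prove the inequality, with its equality case, in an explicit range of ellipticity ratios, which in the plane contains $\Lambda/\lambda\leq4.38$, and we disprove it for large ratios.

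\medskip

\noindent{\bf Résumé.} On minimise à volume fixé, en dimension $n\geq2$, la valeur propre principale d'un opérateur $F(D^2u)$ uniformément elliptique et positivement homogène. Les ensembles optimaux existent et, si $F$ est convexe et ne se ramène pas à un opérateur linéaire, leur bord a une dimension de Hausdorff strictement supérieure à $n-1$. L'inégalité de Faber--Krahn est fausse pour l'opérateur maximal de Pucci dès que $\Lambda>\lambda$, même parmi les domaines convexes réguliers. Pour l'opérateur minimal, elle est vraie lorsque $\Lambda/\lambda$ appartient à un intervalle explicite, et fausse lorsque ce rapport est grand.

\medskip

\noindent{\bf Keywords.} Principal eigenvalue, Faber--Krahn inequality, Pucci operators, Shape optimization.

\medskip

\noindent{\bf MSC2020.} 35P30, 35P15, 35J60, 49Q10, 28A78.
}

\section{Introduction}

A century ago, Faber \cite{Faber} and Krahn \cite{Krahn} proved that the ball has the lowest first Dirichlet eigenvalue of the Laplacian among domains of the same volume. Extremal eigenvalue problems in nondivergence form go back to Pucci \cite{Pucci}, who in 1966 studied the least and the largest first eigenvalue in a class of operators $\tr(A(x)D^2u)$. For the class $\lambda I\leq A(x)\leq\Lambda I$, these two numbers are the principal eigenvalues $\lambda_1^+(\Omega)\leq\lambda_1^-(\Omega)$ of the extremal operators
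$$
\M^+(X)=\max_{\lambda I\leq A\leq\Lambda I}\tr(AX),\qquad \M^-(X)=\min_{\lambda I\leq A\leq\Lambda I}\tr(AX).
$$
The basic question about their dependence on the domain is whether
\begin{equation}\label{FK}
\lambda_1^\pm(\Omega)\geq\lambda_1^\pm(B)\quad\text{when $B$ is a ball and }|B|=|\Omega| .
\end{equation}
There is no Rayleigh quotient to symmetrize. As far as we know, neither inequality has been proved or disproved for any $\Lambda>\lambda$ and $n\geq2$. We show that the first one is always false, and that the true minimizers have fractal boundaries. The second one holds in an explicit range of $\Lambda/\lambda$ and fails when this ratio is large.

The existence theory of principal eigenvalues is well developed. We mention Berestycki, Nirenberg and Varadhan \cite{BNV} for linear operators, \cite{Lions}, \cite{BEQ}, \cite{QS} for convex ones, and \cite{BD}, \cite{Arm} without convexity. Our starting point is the paper of Nornberg \cite{Nor}, where global $C^{1,\alpha}$ estimates lead to principal eigenpairs of Pucci's operators even with unbounded drifts and weights.

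Much less is known about the role of the shape. Lower bounds $\lambda_1\geq c\,|\Omega|^{-2/n}$ with a nonoptimal constant follow from \cite{BNV} and from Cabré's form \cite{Cabre} of the Alexandrov--Bakelman--Pucci (ABP) estimate. The recent solution of Pucci's conjecture \cite{CTW} determines the best integrability exponent in the ABP estimate. Hamel, Nadirashvili and Russ \cite{HNR} proved sharp Faber--Krahn inequalities for nonsymmetric operators whose principal part is in divergence form. For $\M^-$ there are Brunn--Minkowski inequalities and comparisons with the ball of the same mean width, see \cite{Sal}, \cite{CF}.

The work closest to ours is that of Birindelli and Leoni \cite{BL}. They computed $\lambda_1^+$ on a family of plane domains and found that, for fixed area, the most symmetric member of the family is optimal. We also recall that reversed Faber--Krahn inequalities have been studied for the truncated Laplacian \cite{BGI}, \cite{PRS}, which is a strongly degenerate operator. The phenomenon found here occurs arbitrarily close to the Laplacian.

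\medskip

We now describe the setting. Throughout, $n\geq2$, $0<\lambda\leq\Lambda$, and $F$ is a function on symmetric matrices such that
\begin{equation}\label{H}\tag{$H$}
\M^-(X-Y)\leq F(X)-F(Y)\leq\M^+(X-Y),\qquad F(tX)=tF(X)\ \text{ for }t\geq0 .
\end{equation}
As usual in shape optimization, the eigenvalue must be defined for irregular sets. For $\mu\geq0$, let $\Sub_\mu$ be the set of bounded upper semicontinuous functions $u:\rn\to[0,\infty)$, $u\not\equiv0$, which satisfy
$$
F(D^2u)+\mu u\geq0\quad\text{in }\rn
$$
in the viscosity sense. For a measurable set $E$ with $0<|E|<\infty$, put
\begin{equation}\label{def}
\lambda_1(F,E):=\inf\{\mu>0:\ \text{some }u\in\Sub_\mu\text{ vanishes a.e. outside }E\}.
\end{equation}
For a bounded smooth domain this is the usual principal eigenvalue, see remark \ref{consistent}. We write $\lambda_1^\pm(E)=\lambda_1(\M^\pm,E)$. The Faber--Krahn constant of $F$ is the scale invariant quantity
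$$
\mathfrak m(F):=\inf_E\,\lambda_1(F,E)\,|E|^{2/n},
$$
and $E$ is called \emph{optimal} if it attains this infimum. The essential boundary $\partial_*E$ is the set of points where $E$ has neither density $0$ nor density $1$. It is contained in $\partial E$ and does not change when $E$ is modified on a null set.

A convex operator satisfying \eqref{H} has the Bellman form
\begin{equation}\label{Bellman}
F(X)=\max_{A\in\mathcal A}\tr(AX)
\end{equation}
for a compact set $\mathcal A$ of matrices with $\lambda I\leq A\leq\Lambda I$. Our main theorem reads as follows.

\begin{teo}\label{main}
Let $F$ satisfy \eqref{H}. Then optimal sets exist, and each of them is bounded up to a null set. The constant $\mathfrak m(F)$ is positive and equals the infimum over bounded smooth domains.

If moreover $F$ has the form \eqref{Bellman}, the following alternative holds.
\begin{enumerate}[(i)]
\item If all matrices in $\mathcal A$ are proportional, then an ellipsoid is optimal.
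\item Otherwise there is $\kappa=\kappa(n,F)>0$ such that, for every optimal set $E$ and every ball $B$ centered on $\partial_*E$,
$$
\dim_{\mathcal H}(\partial_*E\cap B)\geq n-1+\kappa .
$$
In particular no set of finite perimeter is optimal, and the perimeter tends to infinity along every minimizing sequence of smooth domains of fixed volume.
\end{enumerate}
\end{teo}

Case (ii) applies to $\M^+$ for all $\Lambda>\lambda$. Restricting the problem to convex domains does not restore the optimality of the ball.

\begin{teo}\label{convex}
Let $\Lambda>\lambda$. There are smooth uniformly convex domains $\Omega$, arbitrarily close to the unit ball $B_1$ in $C^2$, such that $|\Omega|=|B_1|$ and $\lambda_1^+(\Omega)<\lambda_1^+(B_1)$.
\end{teo}

The concave operator $\M^-$ behaves differently. Let $r_n$ be the first positive zero of the second derivative of $r^{1-n/2}J_{n/2-1}(r)$. Thus $r_n^2$ is the first positive Neumann eigenvalue of the unit ball, and $r_2=1.841\ldots$, $r_3=2.081\ldots$

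\begin{teo}\label{minimal}
Suppose that
\begin{equation}\label{range}
\frac{\Lambda}{\lambda}\leq1+\frac{r_n^2}{(n-1)^2}\,.
\end{equation}
If $E$ is measurable and $B$ is a ball with $|B|=|E|$, then $\lambda_1^-(E)\geq\lambda_1^-(B)$. Equality holds only if $E$ is a ball up to a null set.

On the other hand, if $\Lambda/\lambda\geq2$, there is a spherical shell $\Omega$ with $|\Omega|=|B_1|$ and
$$
\lambda_1^-(\Omega)\leq C(n)\,(\Lambda/\lambda)^{-1/n}\,\lambda_1^-(B_1).
$$
Hence \eqref{FK} is false for $\lambda_1^-$ when $\Lambda/\lambda$ is large.
\end{teo}

\begin{rmk}
Condition \eqref{range} allows $\Lambda/\lambda\leq4.38$ for $n=2$ and $\Lambda/\lambda\leq2.08$ for $n=3$. We do not determine the exact range of ratios in which the ball minimizes $\lambda_1^-$. In theorem \ref{main}(ii) we do not know the exact dimension, nor whether optimal sets are open.
\end{rmk}

Theorem \ref{main}(ii) rests on the failure of the mean value property. For a genuinely nonlinear convex equation in a half space, suitable periodic boundary data of mean zero produce a solution with a \emph{positive} limit at infinity. A slightly corrugated boundary therefore acts like a flat one placed further out, at no cost in volume. We turn this into a local construction which improves any set that is nearly flat, in measure, in a single small ball. So an optimal set is far from flat at every point and every small scale.

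Several of the ideas have precedents. The failure of the mean value property for periodic solutions is central in Wolff's work on the $p$-Laplacian \cite{Wolff}, and nonlinear averages of boundary data are familiar in homogenization \cite{BM}, \cite{FeK}. The principle that uniform nonflatness raises dimension is due to Bishop and Jones \cite{BJ} and to David \cite{David}; we prove the measure theoretic version that we need. Boundedness is obtained by truncating the eigenfunction, as in variational shape optimization \cite{Bucur}. Theorem \ref{minimal} combines Talenti's level set method \cite{Tal} with the Minkowski inequality of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}.

Section \ref{prelim} collects the tools. Theorem \ref{main} is proved in section \ref{proofmain}, in three parts which treat existence, corrugation and dimension. Sections \ref{secconvex} and \ref{secminimal} contain the proofs of theorems \ref{convex} and \ref{minimal}.

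\section{Preliminaries}\label{prelim}

We write $x=(x',x_n)$, $B_r^+=B_r\cap\{x_n>0\}$ and $\sigma_n=\mathcal H^{n-1}(\partial B_1)$. Sets converge \emph{in measure} if the volume of their symmetric difference tends to zero. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$.

We use freely the standard theory in \cite{CC}, \cite{CIL}, \cite{GT}. This includes comparison and solvability for $F(D^2u)=f$ with continuous data under an exterior cone condition, the ABP and Harnack inequalities, interior estimates, and the Evans--Krylov theorem. Subsolutions are stable under suprema and under the upper relaxed limit $\limsup^*u_k(x)=\limsup_{k\to\infty,\,y\to x}u_k(y)$. Note that a nonnegative function automatically satisfies the subsolution condition at its zeros. For sets of finite perimeter we refer to \cite{Maggi}.

\begin{prop}[\cite{Arm}, see also \cite{QS}, \cite{BD}]\label{eigen}
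Let $F$ satisfy \eqref{H} and let $\Omega$ be a bounded smooth domain. There is a unique number $\mu_\Omega>0$ for which $F(D^2\varphi)+\mu_\Omega\varphi=0$ has a solution which is positive in $\Omega$ and vanishes on $\partial\Omega$. This solution is unique up to a positive factor and lies in $C^{1,\alpha}(\overline\Omega)$. If $\mu<\mu_\Omega$, $u\in C(\overline\Omega)$, $F(D^2u)+\mu u\geq0$ in $\Omega$ and $u\leq0$ on $\partial\Omega$, then $u\leq0$.
\end{prop}

\begin{prop}[\cite{Cabre}]\label{ABP}
Let $O$ be a bounded open set and $f\in C(\overline O)$. If $\psi\in C^2(O)\cap C(\overline O)$ satisfies $\M^+(D^2\psi)\geq-f$ in $O$ and $\psi\leq0$ on $\partial O$, then $\psi\leq C|O|^{1/n}\|f\|_{L^n(O)}$, with $C$ universal.
\end{prop}

\begin{prop}\label{boundary}
Let $h\in C^2(B_1^+)\cap C(\overline{B_1^+})$ be a positive solution of $F(D^2h)=0$ which vanishes on $\{x_n=0\}$. Then, for some $a>0$ and universal $C,\alpha>0$,
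$$
|h(x)-ax_n|\leq Ca\,|x|^{1+\alpha}\quad\text{in }B_{1/2}^+ .
$$
\end{prop}

\begin{proof}
The function $h$ solves a linear uniformly elliptic equation. Krylov's boundary estimate \cite[Theorem 9.31]{GT} gives the inequality with $\sup_{B_{3/4}^+}h$ in place of $a$ on the right. The Carleson estimate \cite{Bau}, \cite{Saf} bounds this supremum by $Ch(e_n/2)$. Harnack's inequality and Hopf's barrier give $h(e_n/2)\leq Ca$.
\end{proof}

\begin{lem}[Lifting]\label{lift}
Let $F$ be convex and let $D\subset B_1$ be a domain with a uniform exterior cone condition. Let $u\geq0$ be a continuous solution of $F(D^2u)+\mu u\geq0$ in an open set containing $\overline D$, where $\mu\geq0$ is below a small universal constant. Then there is a continuous subsolution $h\geq u$ with $h=u$ outside $D$ and $F(D^2h)+\mu h=0$ in $D$. If $u\not\equiv0$ in $D$, then $h>0$ in $D$.
\end{lem}

\begin{proof}
Set $h_0=u$ and solve $F(D^2h_{j+1})=-\mu h_j$ in $D$, with $h_{j+1}=u$ on $\partial D$. The sequence increases by comparison, and it converges uniformly by ABP since $\mu$ is small. Let $h$ be the limit, extended by $u$. A function touching $h$ from above at a point of $\partial D$ also touches $u$ there, so $h$ is a subsolution. The last assertion is the strong maximum principle.
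\end{proof}

In the next statement $H$ is the sum of the principal curvatures, positive for balls. It is needed only in section \ref{secminimal}.

\begin{prop}[Minkowski inequality]\label{Mink}
If $D$ is a bounded open set with smooth boundary and $|D|=|B_r|$, then $\int_{\partial D}H^+\geq(n-1)\sigma_nr^{n-2}$.
\end{prop}

\begin{proof}
Filling the holes of $D$ increases its volume and removes part of its boundary, so we may assume that its complement is connected. For $n=2$, each boundary curve then has total curvature $2\pi$. For $n\geq3$ the inequality is stated in \cite{AFM} with $|H|$, and we recall why $H^+$ suffices.

Let $1<p<n-1$ and $\beta=(n-p)/(p-1)$. Let $w$ be the $p$-capacitary potential of $D$, and let $C_p$ be the $p$-capacity, normalized by $C_p(B_r)=r^{n-p}$. The two effective monotonicity inequalities proved in \cite{AFM} state that
$$
\frac{n-1}{\beta}\int_{\partial D}|Dw|^p\leq\int_{\partial D}|Dw|^{p-1}H,\qquad
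\beta^p\sigma_n\,C_p(D)^{\frac{n-p-1}{n-p}}\leq\int_{\partial D}|Dw|^p .
$$
Use $H\leq H^+$, Hölder's inequality and the isocapacitary inequality $C_p(D)\geq r^{n-p}$. This gives $\int_{\partial D}(H^+)^p\geq(n-1)^p\sigma_nr^{n-p-1}$. Now let $p\to1$.
\end{proof}

We turn to the class $\Sub_\mu$. For $u\in\Sub_\mu$ define
$$
u^\eps(x):=\sup_{y\in\rn}u(y)\,\big(1-|x-y|/\eps\big)^+ .
$$
This function is Lipschitz, satisfies $u(x)\leq u^\eps(x)\leq\sup_{B_\eps(x)}u$, and decreases to $u$ as $\eps\downarrow0$. It is a supremum of nonnegative multiples of translates of $u$, so $u^\eps\in\Sub_\mu$.

\begin{lem}\label{density}
There is a universal $\theta\in(0,1)$ for which the following hold.
\begin{enumerate}[(a)]
\item If $u\in\Sub_\mu$, $\mu r^2\leq\theta$ and $|\{u=0\}\cap B_r(x)|\geq|B_r|/4$, then $u(x)\leq(1-\theta)\sup_{B_{3r}(x)}u$.
\item Let $u_k\in\Sub_{\mu_k}$, with $\mu_k$ bounded. Suppose that, near a point $x$, the $u_k$ are uniformly bounded and $\mathbf 1_{\{u_k>0\}}\to\chi$ weakly$^*$ in $L^\infty$. If $\limsup^*u_k(x)>0$, then the average of $\chi$ on $B_r(x)$ tends to $1$ as $r\to0$.
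\end{enumerate}
\end{lem}

\begin{proof}
Let $M>0$ and $u\leq M$ in $B_{3r}(x)$. For $\eps<r$, the function $w=M-u^\eps$ is nonnegative and satisfies $\M^-(D^2w)\leq\mu M$ in $B_{2r}(x)$. We estimate $|\{w>M/2\}\cap B_r(x)|$ by the weak Harnack inequality \cite[Theorem 4.8]{CC} and let $\eps\to0$. For universal $C,p_0>0$ we obtain
\begin{equation}\label{wh}
|\{u=0\}\cap B_r(x)|\leq C|B_r|\,\big(1-u(x)/M+\mu r^2\big)^{p_0}.
\end{equation}
This proves (a).

For (b), let $m=\limsup^*u_k(x)$. Along a subsequence there are $x_k\to x$ with $u_k(x_k)\to m$. Given $M>m$, we have $u_k\leq M$ in $B_{4r}(x)$ for small $r$ and large $k$. Apply \eqref{wh} at $x_k$ and pass to the limit. The average of $1-\chi$ on $B_r(x)$ is then at most $C(1-m/M+r^2\sup_k\mu_k)^{p_0}$. Let $r\to0$ and then $M\downarrow m$.
\end{proof}

If $u\in\Sub_\mu$ and $|\{u>0\}|<\infty$, then (a) applies with a fixed radius at all distant points. Thus $\limsup_{|x|\to\infty}u\leq(1-\theta)\limsup_{|x|\to\infty}u$, and $u$ tends to zero at infinity. Consequently $u$ attains its maximum, and the sets $\{u\geq\delta\}$, $\delta>0$, are compact.

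\begin{rmk}\label{consistent}
For a bounded smooth domain, $\lambda_1(F,\Omega)=\mu_\Omega$. Indeed, the eigenfunction extended by zero lies in $\Sub_{\mu_\Omega}$. Conversely, let $u\in\Sub_\mu$ vanish a.e. outside $\Omega$. By (b), applied to a constant sequence, it vanishes everywhere outside $\Omega$. Proposition \ref{eigen}, applied to $u^\eps$, gives $\mu\geq\mu_{\Omega+B_\eps}$. Finally $\mu_{\Omega+B_\eps}\to\mu_\Omega$, by the global Hölder estimate for normalized eigenfunctions and the uniqueness of $\mu_\Omega$.
\end{rmk}

\section{Proof of theorem \ref{main}.}\label{proofmain}

\subsection{Existence and Boundedness}

In this part $F$ only satisfies \eqref{H}. Set $V:=\mathfrak m(F)^{n/2}<\infty$. By scaling,
\begin{equation}\label{V}
V=\inf_{u\in\Sub_1}|\{u>0\}|,\qquad\text{and}\qquad\mu^{n/2}\,|\{u>0\}|\geq V\ \text{ for }u\in\Sub_\mu,\ \mu>0 .
\end{equation}
We have $V\geq\frac34|B_{\sqrt\theta}|$. Otherwise lemma \ref{density}(a) would give $\sup u\leq(1-\theta)\sup u$ for some $u\in\Sub_1$. We call $u$ a \emph{minimizer} if $u\in\Sub_1$ and $|\{u>0\}|=V$.

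\begin{lem}\label{compact}
Let $u_k\in\Sub_{\mu_k}$, with $\mu_k\to1$ and $|\{u_k>0\}|\to V$. After translations and along a subsequence, $\{u_k>0\}\to\{u>0\}$ in measure for some minimizer $u$.
\end{lem}

\begin{proof}
Normalize and translate so that $\max u_k=u_k(0)=1$. Pass to a subsequence with $\mathbf 1_{\{u_k>0\}}\to\chi$ weakly$^*$, and let $u=\limsup^*u_k$. Then $u(0)=1$ and $u\in\Sub_1$. By lemma \ref{density}(b), $\chi=1$ a.e. in $\{u>0\}$. Hence
$$
V\leq|\{u>0\}|\leq\int\chi\leq V .
$$
So $u$ is a minimizer and $|\{u_k>0\}\cap\{u>0\}|\to V$. This gives the convergence in measure.
\end{proof}

Thus minimizers exist, and their positivity sets are optimal. Conversely, let $E$ be optimal, scaled so that $\lambda_1(F,E)=1$ and $|E|=V$. Take $u_k\in\Sub_{\mu_k}$ vanishing a.e. outside $E$, with $\mu_k\to1$. By \eqref{V}, $\{u_k>0\}\to E$ in measure. By the lemma, translates of $E$ converge to the positivity set of a minimizer. The translations are bounded because $|E|<\infty$. Therefore \emph{up to dilations and null sets, the optimal sets are exactly the sets $\{u>0\}$ with $u$ a minimizer.}

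\begin{lem}\label{trunc}
Let $u$ be a minimizer. There is $C>0$ such that, for all small $\delta>0$ and all $\eps$ small depending on $\delta$, some continuous $y\in\Sub_{1+C\delta}$ satisfies
$$
(u-2\delta)^+\leq y\leq(u^\eps-\delta)^+ .
$$
\end{lem}

\begin{proof}
Let $0<t<\max u$, to be fixed below, and let $\delta\leq t/4$. The sets $\{u^\eps\geq\delta\}$ are compact and decrease to $\{u\geq\delta\}$. Consider the compact set $S=\{\delta\leq u^\eps\leq t\}$. For small $\eps$,
$$
|S|\leq|\{u^\eps\geq\delta\}|-|\{u>t\}|<|\{0<u\leq t\}|+t=:m(t).
$$
Choose a smooth bounded open set $O\supset\{u^\eps\geq\delta\}$ with $|O|\leq V+1$. Choose also a smooth function $0\leq f\leq1$ with $f=1$ on $S$ and $\int f^n\leq m(t)$. Let $\psi\geq0$ be the classical solution of $\M^+(D^2\psi)=-f$ in $O$, with $\psi=0$ outside $O$. Since $m(t)\to0$ as $t\to0$, proposition \ref{ABP} allows us to fix $t$, independently of $\delta$ and $\eps$, so that $\psi\leq1/2$.

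Set $y=(u^\eps-\delta-2\delta\psi)^+$, which satisfies the required bounds. In $\{y>0\}\subset O$ we have, by \eqref{H} and in the viscosity sense,
$$
F(D^2y)\geq-u^\eps+2\delta f\geq-y-2\delta(1-f).
$$
At a point of $\{y>0\}$ where $f<1$ we have $u^\eps>t$, and so $y\geq t/2$. Hence $y\in\Sub_{1+4\delta/t}$.
\end{proof}

Taking $\delta_k\to0$ and $\eps_k$ small enough, we obtain continuous, compactly supported functions $y_k\in\Sub_{\mu_k}$, with $y_k\leq\max u$, such that
\begin{equation}\label{approx}
\mu_k\to1,\quad y_k\to u\ \text{in }L^1,\quad\text{both $\{y_k>0\}$ and $\operatorname{supp}y_k$ tend to $\{u>0\}$ in measure.}
\end{equation}
Enclose $\operatorname{supp}y_k$ in a smooth bounded open set of volume $V+o(1)$. A component on which $y_k\not\equiv0$ has eigenvalue at most $\mu_k$. So $\mathfrak m(F)$ is also the infimum over smooth domains.

Next, lemma \ref{trunc} and \eqref{V} give $(1+C\delta)^{n/2}|\{u\geq\delta\}|\geq V$ when $\eps\to0$. That is,
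$$
|\{0<u<\delta\}|\leq C\delta\quad\text{for small }\delta .
$$
Suppose that $u<\delta$ outside $B_R$. Then $|\{u>0\}\setminus B_R|\leq C\delta$. Lemma \ref{density}(a), with $r=C'\delta^{1/n}$, shows that $u<(1-\theta)\delta$ outside $B_{R+3r}$. Since $u\to0$ at infinity, we may start from a small $\delta$ and iterate. The increments of the radius form a convergent geometric series, so $u$ has compact support. This proves the first paragraph of theorem \ref{main}.

Suppose now that all matrices in $\mathcal A$ are proportional, and let $A_0$ be the smallest one. For $u\geq0$, the inequality $F(D^2u)+\mu u\geq0$ is equivalent to $\tr(A_0D^2u)+\mu u\geq0$. So (i) is the classical Faber--Krahn inequality after a linear change of variables.

\subsection{Corrugation of a Flat Boundary}

From now until the end of this section, $F$ has the form \eqref{Bellman} and $\mathcal A$ contains two nonproportional matrices $A_1,A_2$. This hypothesis is preserved by rotations of the coordinates. The aim of this part is the following local improvement.

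\begin{prop}\label{surgery}
There is $\eta=\eta(n,F)>0$ with the following property. Let $u\in\Sub_\mu$ be continuous, and let $B=B_r(x_0)$ with $\mu r^2\leq\eta$. Suppose that
$$
|(\{u>0\}\,\triangle\,\Pi)\cap B|\leq\eta|B|
$$
for some half space $\Pi$ with $x_0\in\partial\Pi$. Then there is $\widetilde u\in\Sub_\mu$, equal to $u$ outside $B$, such that
$$
|\{\widetilde u>0\}\cap B|\leq|\{u>0\}\cap B|-\eta|B| .
$$
\end{prop}

We begin with the boundary layer. This is the only step that uses the nonlinearity of $F$.

\begin{lem}\label{layer}
There are $\beta,\tau,m>0$, a vector $0\neq\xi\perp e_n$, and $W\in C^2(\{x_n\geq-\tau\})$, depending only on $x_n$ and $2\pi$-periodically on $\xi\cdot x$, such that
$$
F(D^2W)=0,\qquad|W|+|DW|\leq Ce^{-\beta x_n},
$$
and the mean of $W$ on $\{x_n=0\}$ equals $-m$.
\end{lem}

\begin{proof}
For $A\in\mathcal A$ and $0\neq\xi\perp e_n$, let $z_A(\xi)$ be the root with positive real part of
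$$
A_{nn}z^2-2i(A\xi\cdot e_n)z-A\xi\cdot\xi=0 .
$$
Then $W_A=\operatorname{Re}\,e^{i\xi\cdot x-z_Ax_n}$ solves $\tr(AD^2W_A)=0$, so $F(D^2W_A)\geq0$. We have $\operatorname{Im}z_A=A\xi\cdot e_n/A_{nn}$ and $|z_A|^2=A\xi\cdot\xi/A_{nn}$. Hence the function $z_A$ determines $A/A_{nn}$, and we can fix $\xi$ with $z_{A_1}(\xi)\neq z_{A_2}(\xi)$.

Comparison holds for bounded classical sub and supersolutions in $\{x_n>0\}$. To see it, extend the positive part of their difference by zero and apply lemma \ref{density}(a) for $\M^+$, with $\mu=0$ and $r$ large. Let $W_0$ be the bounded solution of $F(D^2W_0)=0$ in $\{x_n>0\}$ with boundary values $\cos(\xi\cdot x)$, obtained by exhaustion with half balls. By uniqueness it depends only on $x_n$ and periodically on $\xi\cdot x$.

By comparison, the supremum $M_t$ and the infimum $m_t$ of $W_0$ on $\{x_n\geq t\}$ are attained on $\{x_n=t\}$. Apply Harnack's inequality to $M_t-W_0$ and $W_0-m_t$ on one period of $\{x_n=t+1\}$. This gives $M_{t+1}-m_{t+1}\leq(1-c)(M_t-m_t)$ for a fixed $c>0$. Thus $W_0$ converges exponentially to a constant $\ell$ as $x_n\to\infty$. By interior estimates, $DW_0$ decays exponentially too.

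We show that $\ell>0$. Comparison gives $W_0\geq\max(W_{A_1},W_{A_2})$. The functions $W_{A_1}$ and $W_{A_2}$ have mean zero on every horizontal hyperplane, and they differ on some hyperplane $\{x_n=t\}$. So $W_0$ has positive mean there. Consider the bounded solution of $\tr(A_1D^2v)=0$ in $\{x_n>t\}$ which equals $W_0$ on that hyperplane. It lies below $W_0$, and by Fourier series it converges to this positive mean. Hence $\ell>0$.

The mean of $W_0$ on $\{x_n=2\tau\}$ tends to zero with $\tau$. So $W=W_0(\cdot+2\tau e_n)-\ell$ has the required properties for small $\tau$.
\end{proof}

\begin{lem}\label{barrier}
There are $\sigma>0$ and a nonnegative $\phi\in C(\overline B_1)$, with $F(D^2\phi)\geq0$ in $B_1$, such that
\begin{gather}
\phi\geq x_n^++\sigma\ \text{ on }\partial B_{1/2},\qquad\phi\leq(x_n-\sigma)^+\ \text{ on }\partial B_1,\label{b1}\\
|\{\phi>0\}\cup(B_1^+\setminus B_{1/2})|\leq|B_1^+|-\sigma .\label{b2}
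\end{gather}
\end{lem}

\begin{proof}
Let $\zeta\geq0$ be a smooth function of $x'$, supported in $\{|x'|<1/4\}$, with integral $1$. Put
$$
\psi(x)=|x+e_n/8|^{-p}-(3/4)^{-p},\qquad p=n\Lambda/\lambda .
$$
Then $\M^-(D^2\psi)\geq0$ away from $-e_n/8$. Also $\psi>0$ on $\partial B_{1/2}$ and $\psi<0$ on $\partial B_1$. For large $k$ consider, in $\{x_n\geq-\tau/k\}$,
$$
w(x)=\zeta(x')W(kx)+C_1k^{-1}e^{-\beta kx_n}+c_1\psi(x).
$$
The terms of $D^2w$ in which $\zeta$ is differentiated are bounded by $Cke^{-\beta kx_n}$. By \eqref{H},
$$
F(D^2w)\geq k^2\zeta\,F(D^2W(kx))+(\lambda\beta^2C_1-C)\,ke^{-\beta kx_n}\geq0
$$
for a suitable $C_1$ independent of $k$.

As $k\to\infty$, we have $\int\zeta(x')W(kx',0)\,dx'\to-m$. Moreover $w\to c_1\psi$ uniformly on the closed upper halves of $\partial B_{1/2}$ and $\partial B_1$, because $x_n\geq1/4$ at the points of these half spheres where $\zeta\neq0$. We fix first $c_1>0$ small and then $k$ large. Then $w>0$ on the first half sphere, $w<0$ on the second, and
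$$
I:=\int_{|x'|<1/2}w(x',0)\,dx'+\int_{1/2<|x'|<1}w^+(x',0)\,dx'<0 .
$$

For small $\eps>0$, let $\phi_0=(x_n+\eps w)^+$ where $x_n\geq-\tau/k$, and $\phi_0=0$ in the rest of $\overline B_1$. This is a continuous subsolution. It satisfies $\phi_0>x_n$ on $\partial B_{1/2}\cap\{x_n\geq0\}$, and $\phi_0\leq(x_n-c\eps)^+$ on $\partial B_1$ for some $c>0$. Its positivity set is the region above a graph $x_n=-\eps w(x',0)+O(\eps^2)$. Therefore
$$
|\{\phi_0>0\}\cup(B_1^+\setminus B_{1/2})|=|B_1^+|+\eps I+o(\eps)<|B_1^+| .
$$
Fix such an $\eps$. Let $\phi$ be the lifting of $\phi_0$, with $\mu=0$, in a shell around $\partial B_{1/2}$ so thin that the last inequality remains strict. Then $\phi\geq\phi_0$ and $\phi>0$ in the shell, so $\phi>x_n^+$ on all of $\partial B_{1/2}$. It remains to take $\sigma$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surgery}]
Suppose that the statement fails for $\eta=1/k$, for every $k$. We rescale, pass to a subsequence and fix suitable rotated coordinates. This produces continuous $u_k\in\Sub_{\mu_k}$ with $\mu_k\to0$ and
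$$
\{u_k>0\}\cap B_1\to B_1^+\quad\text{in measure}.
$$
We reach a contradiction by modifying $u_k$ inside $B_1$ so as to save a volume independent of $k$.

Take $\sigma,\phi$ from lemma \ref{barrier}. By proposition \ref{boundary} there is $\rho\in(0,1/8)$ with the following property. If $h$ is a positive solution of $F(D^2h)=0$ in $B_{1/4}^+$, continuous up to the boundary and zero on $\{x_n\leq0\}$, then for some $a>0$
\begin{equation}\label{flat}
|h(\rho x)/(a\rho)-x_n^+|\leq\sigma/2\quad\text{in }\overline B_1 .
\end{equation}
The number $\rho$ does not depend on $h$. Choose $d\in(0,1/8)$ so that the shell $T=\{\,||x|-1/2|<d\,\}$ has volume at most $\sigma\rho^n/2$.

Let $h_k$ be the lifting of $u_k$ in the connected set $D=B_{1/2}^+\cup T$. Then $\{h_k>0\}=\{u_k>0\}\cup D$. So the lifting adds a volume of at most $\sigma\rho^n/2+o(1)$, and $\{h_k>0\}\cap B_{3/8}\to B_{3/8}^+$ in measure. We multiply $u_k$ and $h_k$ by a constant so that $\max_{\partial B_{1/2}}h_k=1$.

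\begin{claim}
Along a subsequence, $h_k$ converges uniformly in $\overline B_{1/4}$ to a function $h$ to which \eqref{flat} applies.
\end{claim}

Since $\mu_k\to0$, ABP gives $h_k\leq2$ in $B_{1/2}$. The sphere $\partial B_{1/2}$ is a compact subset of $D$. By Harnack's inequality and interior estimates, a subsequence of $h_k$ converges locally uniformly in $D$ to a positive solution $h$ of $F(D^2h)=0$. By lemma \ref{density}(b), $\limsup^*h_k=0$ on $B_{3/8}\cap\{x_n\leq0\}$, since the upper half space has density at most $1/2$ at these points. Hence $h$, extended by zero, is continuous in $B_{3/8}$, and $h_k\to h$ locally uniformly there. This proves the claim.

For large $k$, the function $v_k(x)=h_k(\rho x)/(a\rho)$ thus satisfies $|v_k-x_n^+|<\sigma$ in $\overline B_1$. By \eqref{b1}, $\phi>v_k$ on $\partial B_{1/2}$ and $\phi\leq v_k$ on $\partial B_1$. Define
$$
\widetilde v_k=\phi\ \text{ in }B_{1/2},\qquad\widetilde v_k=\max(\phi,v_k)\ \text{ in }B_1\setminus B_{1/2},\qquad\widetilde v_k=v_k\ \text{ outside }B_1 .
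$$
This continuous function equals $\phi$ near $\partial B_{1/2}$. Near $\partial B_1$ it lies above $v_k$, with equality on $\partial B_1$. Hence $\widetilde v_k\in\Sub_{\rho^2\mu_k}$. Since $\{v_k>0\}\cap B_1\to B_1^+$ in measure, \eqref{b2} gives
$$
|\{\widetilde v_k>0\}\cap B_1|\leq|\{v_k>0\}\cap B_1|-\sigma+o(1).
$$
The function $\widetilde u_k=a\rho\,\widetilde v_k(\cdot/\rho)$ lies in $\Sub_{\mu_k}$ and equals $u_k$ outside $B_1$. Taking the cost of the lifting into account, it saves a volume of at least $\sigma\rho^n/2-o(1)$. This is the desired contradiction.
\end{proof}

\subsection{Dimension of the Boundary}

Let $u$ be a minimizer and $E=\{u>0\}$. Put $\eta_0=\eta/2$ and $r_0=\sqrt{\eta_0}$. We claim that
\begin{equation}\label{nonflat}
|(E\,\triangle\,\Pi)\cap B_r(x)|\geq\eta_0|B_r|\quad\text{for every half space $\Pi$, every $x\in\partial\Pi$ and every }r\leq r_0 .
\end{equation}
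Otherwise proposition \ref{surgery} would apply to the functions $y_k$ in \eqref{approx}, for large $k$. It would produce elements of $\Sub_{\mu_k}$ whose positivity sets have volume at most $V-\eta|B_r|+o(1)$. This contradicts \eqref{V}. The rest of the argument is geometric.

\begin{lem}\label{dimension}
Let a measurable set $E$ satisfy \eqref{nonflat}. There is $s=s(n,\eta_0)>n-1$ such that $\mathcal H^s(\partial_*E\cap B)>0$ for every open ball $B$ with $0<|E\cap B|<|B|$.
\end{lem}

\begin{proof}
All cubes below have side $\ell(Q)\leq r_0$. Write $d(Q)=|E\cap Q|/|Q|$ and $c_0=2^{-n-1}$, and fix
$$
0<\delta<\min\{c_0,\ \eta_0/2,\ \eta_0|B_{1/2}|/2\}.
$$
Call $Q$ \emph{empty} if $d(Q)<\delta$, \emph{full} if $d(Q)>1-\delta$, and \emph{mixed} otherwise. Call it \emph{balanced} if $c_0\leq d(Q)\leq1-c_0$. A full cube and an empty cube of the same side $\ell$ cannot share a face, since \eqref{nonflat} would fail in the ball of radius $\ell/2$ about the center of that face. Set $L=4/\delta$.

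\begin{claim}
There is $N=2^j\geq2$, depending only on $n$ and $\eta_0$, with this property: when a balanced cube is divided into $N^n$ equal cubes, at least $LN^{n-1}$ of them are mixed.
\end{claim}

Suppose not. After rescaling we have sets $E_N$, with $N\to\infty$, which satisfy \eqref{nonflat} for $r\leq1$. For each of them the unit cube $Q$ is balanced and has fewer than $LN^{n-1}$ mixed subcubes. Let $G_N$ be the union of the full subcubes. Each face of $\partial G_N$ inside $Q$ belongs to a mixed cube, so the perimeter of $G_N$ in the interior of $Q$ is at most $2nL$. Along a subsequence, $G_N$ converges in measure to a set $G$ of finite perimeter.

The mixed cubes have total volume at most $L/N$. Hence
$$
\limsup_{N\to\infty}|(E_N\triangle G)\cap D|\leq\delta|D|\quad\text{for every ball or cube }D\subset Q .
$$
Taking $D=Q$ and using $\delta<c_0$, we get $0<|G|<1$. So $G$ has a reduced boundary point in the interior of $Q$. By De Giorgi's blow-up theorem, in some small ball $D$ about this point $G$ differs from a half ball by at most $\eta_0|D|/2$. Since $\delta<\eta_0/2$, this contradicts \eqref{nonflat} for $E_N$. The claim is proved.

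Next, every mixed cube $Q'$ contains finitely many disjoint balanced dyadic subcubes of total volume at least $\delta|Q'|/2$. If $Q'$ is balanced, take $Q'$ itself. If $d(Q')<c_0$, consider the maximal dyadic subcubes with $d\geq c_0$. They satisfy $d\leq2^nc_0=1/2$ and cover almost all of $E\cap Q'$, so finitely many of them suffice. The case $d(Q')>1-c_0$ is symmetric.

By the density theorem and the continuity of $d$ under translations, $B$ contains a closed balanced cube $Q_0$. Give it mass $\nu(Q_0)=\ell(Q_0)^s$, where $s\in(n-1,n]$ is defined by $N^s=2N^{n-1}$. Whenever a balanced cube $Q$ has been selected, divide its mass equally among its mixed subcubes $Q'$ of side $\ell(Q)/N$. In each $Q'$ select balanced cubes as above, and divide the mass of $Q'$ among them in proportion to volume. Repeat indefinitely.

Suppose that $\nu(Q)\leq\ell(Q)^s$, and let $D\subset Q'$ be dyadic. The newly selected cubes contained in $D$ have total mass at most
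$$
\frac{\ell(Q)^s}{LN^{n-1}}\cdot\frac2\delta\Big(\frac{\ell(D)}{\ell(Q')}\Big)^n
=\ell(Q')^s\Big(\frac{\ell(D)}{\ell(Q')}\Big)^n\leq\ell(D)^s .
$$
By induction $\nu(Q)\leq\ell(Q)^s$ for every selected cube. Considering the smallest selected cube that contains it, we see that any dyadic subcube $D$ of $Q_0$ receives mass at most $N^s\ell(D)^s$. The limiting measure therefore satisfies $\nu(B_r(x))\leq Cr^s$. It is carried by points lying in the closures of arbitrarily small balanced cubes, and such points belong to $\partial_*E$. The mass distribution principle concludes the proof.
\end{proof}

The lemma gives the dimension bound in theorem \ref{main}(ii), with $\kappa=s-n+1$. A set of finite perimeter has $\mathcal H^{n-1}(\partial_*E)<\infty$, so it cannot be optimal. Finally, suppose that a minimizing sequence of smooth domains of volume $V$ had a subsequence with bounded perimeters. Applying lemma \ref{compact} to their eigenfunctions, and using the lower semicontinuity of the perimeter, we would obtain an optimal set of finite perimeter. This completes the proof of theorem \ref{main}. \qed

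\section{Convex domains}\label{secconvex}

To preserve convexity, a corrugation of frequency $k$ must have amplitude at most of order $k^{-2}$. We will see that it still saves a volume of order $k^{-2}$, while the errors are of order $k^{-3}$.

\begin{proof}[Proof of Theorem \ref{convex}]
Let $\mu=\lambda_1^+(B_1)$. By proposition \ref{eigen} the eigenfunction is radial, say $U(|x|)$, and by Hopf's lemma we may normalize it by $U'(1)=-1$. Near $r=1$ the equation forces $U''>0$, so it reads
$$
\Lambda U''+\lambda(n-1)U'/r+\mu U=0 .
$$
Extend $U$ smoothly past $r=1$ by this equation. Write $\omega=x/|x|$ and $A(x)=\lambda I+(\Lambda-\lambda)\,\omega\otimes\omega$. Then $\tr(AD^2U)+\mu U=0$ in a fixed closed shell $T$ around $\partial B_1$. Let $C_0=1+\sup_T\|D^2U\|$.

If $\|X\|\leq C_0$ and $\tau\perp\omega$ is a unit vector, then
\begin{equation}\label{gain}
\M^+(X)\geq\tr(AX)+c_0\,(X\omega\cdot\tau)^2,\qquad c_0=\frac{\Lambda-\lambda}{2C_0}>0 .
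\end{equation}
Indeed, for $\omega_t=\omega\cos t+\tau\sin t$ we have $\M^+(X)\geq\lambda\tr X+(\Lambda-\lambda)X\omega_t\cdot\omega_t$. Also $X\omega_t\cdot\omega_t\geq X\omega\cdot\omega+2tX\omega\cdot\tau-2C_0t^2$. Optimizing in $t$ gives \eqref{gain}.

Let $\vartheta=\arg(x_1+ix_2)$ and $\varrho=(\omega_1^2+\omega_2^2)^{1/2}$. Let $\zeta=\zeta(\varrho)$ be smooth, equal to $0$ for $\varrho\leq1/2$ and to $1$ near $\varrho=1$. For a large integer $k$ set
$$
\gamma=\frac{\sqrt{\lambda/\Lambda}}{\varrho},\qquad s=k\gamma\,(1-|x|),\qquad\beta=\tfrac12\sqrt{\lambda/\Lambda},\qquad\mathcal E=e^{-\beta k(1-|x|)} .
$$
With $b=c_0/(16\Lambda)$ and a small $\delta>0$, define in $T_k=T\cap\{|x|\leq1+k^{-3/2}\}$ the smooth function
$$
w=k^{-2}\Big[\delta\,\zeta e^{-s}\cos k\vartheta-b\,\delta^2\zeta^2e^{-3s}\Big(\frac19-\frac{\cos2k\vartheta}{5}\Big)+\delta^3\mathcal E\Big].
$$
The constants in the $O$ terms below do not depend on $\delta$ or $k$.

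On the support of $\zeta$ we have $D\vartheta\perp\omega$ and
$$
Ds=-k\gamma\omega+O(|s|),\quad D^2s=O(k),\quad\lambda|D\vartheta|^2=\Lambda\gamma^2+O(|s|/k),\quad(1+|s|)^2e^{-s}=O(\mathcal E).
$$
Thus, to leading order, $k^{-2}\tr(AD^2\,\cdot\,)$ acts on the first two terms in the bracket as $\Lambda\gamma^2$ times the Laplacian in the variables $(k\vartheta,s)$. With $\tau=D\vartheta/|D\vartheta|$, we obtain
\begin{align*}
\tr(AD^2w)+\mu w&=-2\Lambda b\,\gamma^2\delta^2\zeta^2e^{-3s}\sin^2k\vartheta+\Lambda\beta^2\delta^3\mathcal E+O(\mathcal E/k),\\
D^2(U+w)\,\omega\cdot\tau&=-\gamma|D\vartheta|\,\delta\,\zeta e^{-s}\sin k\vartheta+O\big((\delta^2+1/k)\,\mathcal E\big).
\end{align*}
Off the support of $\zeta$ the first identity holds without its first term, and the second is not needed. Also $w=O(k^{-2})$, $Dw=O(k^{-1})$ and $D^2w=O(\delta)$.

For large $k$ we have $e^{-s}\leq2$ and $|D\vartheta|^2\geq1/2$ on the support of $\zeta$ in $T_k$. Therefore
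$$
c_0\big(D^2(U+w)\,\omega\cdot\tau\big)^2\geq\frac{c_0}{8}\,\gamma^2\delta^2\zeta^2e^{-3s}\sin^2k\vartheta-C(\delta^4+k^{-2})\,\mathcal E .
$$
Since $2\Lambda b=c_0/8$, inequality \eqref{gain} yields
$$
\M^+(D^2(U+w))+\mu(U+w)\geq\big(\Lambda\beta^2\delta^3-C\delta^4-C/k\big)\,\mathcal E\geq0\quad\text{in }T_k,
$$
provided that $\delta$ is small and then $k$ is large.

Multiply $w$ by a fixed cutoff which vanishes near the inner boundary of $T$ and equals $1$ near and outside $\partial B_1$, and extend it by zero to the inner ball. This creates an error $O(e^{-ck})$, with $c>0$, in a region where $U$ is bounded below. Moreover $U+w<0$ on $\{|x|=1+k^{-3/2}\}$. Hence $(U+w)^+$, extended by zero, belongs to $\Sub_{\mu+Ce^{-ck}}$. Its positivity set $\Omega$ satisfies
\begin{equation}\label{eigconv}
\lambda_1^+(\Omega)\leq\mu+Ce^{-ck}.
\end{equation}

By the implicit function theorem, $\Omega=\{|x|<1+g(\omega)\}$ for a smooth function $g$ with $g=w|_{\partial B_1}+O(k^{-3})$ and $\|g\|_{C^2}=O(\delta+1/k)$. So $\Omega$ is uniformly convex and as close to $B_1$ in $C^2$ as we wish. The oscillating terms in $w$ have integral zero on $\partial B_1$, and so
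$$
|\Omega|=|B_1|+k^{-2}\Big(-\frac{b\,\delta^2}{9}\int_{\partial B_1}\zeta^2+\sigma_n\delta^3\Big)+O(k^{-3}).
$$
The coefficient of $k^{-2}$ is negative for small $\delta$. Together with \eqref{eigconv}, this gives $\lambda_1^+(\Omega)|\Omega|^{2/n}<\mu|B_1|^{2/n}$ for large $k$. A dilation restores the volume.
\end{proof}

\section{The minimal operator}\label{secminimal}

In this section $F=\M^-$. Dividing by $\Lambda$, we assume that $\Lambda=1$ and $\lambda=1/K$. We first describe the radial eigenfunction and a multiplier associated with it.

Set $\tau(r)=1$ for $r\leq r_n$ and $\tau(r)=K$ for $r>r_n$. Let $U$ be the $C^1$ solution of
\begin{equation}\label{ode}
U''+\tau\Big(\frac{n-1}{r}\,U'+U\Big)=0,\qquad U(0)=1,\quad U'(0)=0 .
\end{equation}
On $[0,r_n]$ it is a multiple of $r^{1-n/2}J_{n/2-1}(r)$. This Bessel function has positive second derivative at its first zero, so $U>0$ on $[0,r_n]$. Since $U''(r_n)=0$, we have $U\in C^2$. Solutions of \eqref{ode} oscillate for large $r$, so $U$ has a first zero $R>r_n$. On $[0,R]$ define
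$$
\varpi(r)=\max(1,r/r_n)^{(K-1)(n-1)},\qquad q=\varpi U,\qquad\mathcal I(r)=\int_0^r\tau(\rho)\,q(\rho)\,\rho^{n-1}d\rho .
$$
Equation \eqref{ode} says that $-(\varpi r^{n-1}U')'=\tau q\,r^{n-1}$. Hence, for $r\neq r_n$,
\begin{equation}\label{adjoint}
\mathcal I=-\varpi r^{n-1}U'=-r^{n-1}q'+(\tau-1)(n-1)\,r^{n-2}q .
\end{equation}
In particular $U'<0$ on $(0,R]$.

\begin{lem}\label{radial}
We have $\lambda_1^-(B_R)=1$. Under \eqref{range}, $q'<0$ on $(0,R]\setminus\{r_n\}$.
\end{lem}

\begin{proof}
The positive function $Z=-U'$ satisfies, for $r\neq r_n$,
$$
Z''+\tau\,\frac{n-1}{r}\,Z'=\tau\Big(\frac{n-1}{r^2}-1\Big)Z .
$$
We have $Z'>0$ on $(0,r_n)$ and $Z'(r_n)=0$. So $Z''(r_n^-)\leq0$, which gives $r_n^2\geq n-1$. It follows that $r^{K(n-1)}Z'$ decreases on $(r_n,R)$, and thus $U''\geq0$ there. Consequently \eqref{ode} is the equation $\M^-(D^2U)+U=0$, and $\lambda_1^-(B_R)=1$.

On $(0,r_n)$ we have $q'=U'<0$, and also $q'(R)=\varpi(R)U'(R)<0$. On $[r_n,R)$ the function $h=-rU'/U$ satisfies
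$$
rh'=h^2-(K(n-1)-1)\,h+Kr^2,\qquad h(r_n)=\frac{r_n^2}{n-1},\qquad h'(r_n)>0 .
$$
At a first zero of $h'$ we would have $h''=2K>0$, which is impossible. So $h$ increases. By \eqref{range}, $rq'/q=(K-1)(n-1)-h<0$ on $(r_n,R)$.
\end{proof}

\begin{lem}\label{key}
Assume \eqref{range}. Let $v\in\Sub_\mu\cap C_c^\infty(\rn)$ with $|\{v>0\}|\leq|B_R|$. Define $r(t)$ by $|B_{r(t)}|=|\{v>t\}|$. Let $P(t)$ be the perimeter of $\{v>t\}$, and let $P_0(t)=\sigma_nr(t)^{n-1}$. Then
\begin{equation}\label{deficit}
\int_0^{\max v}|q'(r(t))|\,\frac{P(t)^2-P_0(t)^2}{P_0(t)}\,dt\leq(\mu-1)\,\sigma_n\int_0^{\max v}\mathcal I(r(t))\,dt .
\end{equation}
In particular, by the isoperimetric inequality, $\mu\geq1$.
\end{lem}

\begin{proof}
We have $\M^-(X)\leq\tr X$ and $K\M^-(X)=\tr X-(K-1)\tr X^-$, where $X^-\geq0$ is the negative part of $X$. Let $H$ denote the mean curvature of the superlevel sets of $v$, and set $H=0$ at critical points. The quantity $|Dv|H$ is minus the trace of $D^2v$ on the tangent space, so $|Dv|H^+\leq\tr(D^2v)^-$. Therefore, for both $\tau=1$ and $\tau=K$,
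\begin{equation}\label{pointwise}
-\Delta v+(\tau-1)|Dv|H^+\leq\mu\tau v .
\end{equation}
Let $D$ be the set $\{v>0\}$ with the countably many level sets of positive volume removed. On any level set, the left side of \eqref{pointwise} vanishes a.e. We take $\tau=\tau(r(v))$, multiply \eqref{pointwise} by $q(r(v))$ and integrate over $D$. We estimate the three resulting terms in turn.

By lemma \ref{radial}, $g(t)=q(r(t))$ is nonnegative and nondecreasing. The function $J(t)=-\int_{\{v>t\}}\Delta v$ is continuous, and $J(0)=0$. At regular values, hence a.e. by Sard's theorem, $J(t)=\int_{\{v=t\}}|Dv|\geq0$. The coarea formula gives $P_0|r'|\geq\int_{\{v=t\}}|Dv|^{-1}$ for a.e. $t$. So $J|r'|\geq P^2/P_0$ by the Cauchy--Schwarz inequality. Using Fubini's theorem and discarding the singular part of $dg$, we get
$$
-\int_Dg(v)\,\Delta v=\int J\,dg\geq\int J\,|q'(r)|\,|r'|\,dt\geq\int|q'(r)|\,\frac{P^2}{P_0}\,dt .
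$$

By the coarea formula and proposition \ref{Mink},
$$
\int_D(\tau-1)\,g(v)\,|Dv|H^+\geq\sigma_n\int(\tau(r)-1)(n-1)\,r^{n-2}q(r)\,dt .
$$

For the last term, note that $|\{t_1<v\leq t_2\}|=|B_{r(t_1)}|-|B_{r(t_2)}|$ and that no level of $v$ has positive volume in $D$. So the image of Lebesgue measure on $D$ under $r(v)$ is at most $\sigma_n\rho^{n-1}d\rho$. Hence
$$
\int_D(\tau q)(r(v))\,v=\int\Big(\int_{D\cap\{v>t\}}(\tau q)(r(v))\Big)dt\leq\sigma_n\int\mathcal I(r(t))\,dt .
$$
These three estimates and identity \eqref{adjoint} give \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Assume \eqref{range} and let $u$ be a minimizer. By lemma \ref{radial}, $V\leq|B_R|$. The functions $y_k$ in \eqref{approx} satisfy $\tr(AD^2y_k)+\mu_ky_k\geq0$ for every constant matrix with $K^{-1}I\leq A\leq I$. These inequalities hold in the viscosity sense, hence in distributions, so they are preserved by mollification. We thus obtain uniformly bounded functions $v_k\in\Sub_{\mu_k}\cap C_c^\infty(\rn)$ with
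$$
v_k\to u\ \text{ in }L^1,\qquad\mu_k\to1,\qquad|\{v_k>0\}|\to V .
$$
If $V<|B_R|$, dilating $v_k$ by a fixed factor slightly larger than $1$ would contradict lemma \ref{key}. So $V=|B_R|$. This means that balls are optimal, which is the Faber--Krahn inequality.

For the equality case, dilate $v_k$ by factors tending to $1$ so that $|\{v_k>0\}|\leq|B_R|$. Along a subsequence, $\{v_k>t\}\to\{u>t\}$ in measure for a.e. $t>0$. For small $t$ the corresponding radii are close to $R$, where $|q'|$ is bounded below. The right side of \eqref{deficit} tends to zero. By Fatou's lemma and the lower semicontinuity of the perimeter, $\{u>t\}$ gives equality in the isoperimetric inequality for a.e. small $t$. These sets are therefore balls up to null sets, and so is their increasing union $\{u>0\}$. Since $u$ was an arbitrary minimizer, every optimal set is a ball.

Now let $K\geq2$ be arbitrary and put $\gamma=(K(n-1)-1)/2\geq K/4$. A direct computation gives
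$$
\M^-(D^2|x|^{-\gamma})=-\frac{\gamma^2}{K}\,|x|^{-\gamma-2}.
$$
Some positive multiple of $|x|^{-\gamma}$ touches the eigenfunction of $B_1$ from above at a point of $B_1\setminus\{0\}$. Hence
\begin{equation}\label{ball}
\lambda_1^-(B_1)\geq\gamma^2/K\geq K/16 .
\end{equation}
On the shell $\Omega=\{\sqrt K<|x|<\sqrt K+\pi\}$ consider $v=\sin^2s$, where $s=|x|-\sqrt K$, extended by zero. By the superadditivity of $\M^-$, in $\Omega$ we have
$$
\M^-(D^2v)\geq\frac2K\cos^2s-2\sin^2s-\frac{2(n-1)}{\sqrt K}\,|\sin s\cos s|\geq-\Big(2+\frac{(n-1)^2}{2}\Big)v .
$$
Thus $\lambda_1^-(\Omega)\leq C(n)$, while $|\Omega|\leq C(n)K^{(n-1)/2}$. It follows that $\lambda_1^-(\Omega)|\Omega|^{2/n}\leq C(n)K^{1-1/n}$. We rescale $\Omega$ to the volume of $B_1$ and compare with \eqref{ball}.
\end{proof}

\end{document}
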